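\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Or}{\mathrm{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}

\numberwithin{equation}{section}
\newtheorem{thmnr}{Theorem}[section]
\newtheorem{propnr}[thmnr]{Proposition}
\newtheorem{lemnr}[thmnr]{Lemma}
\newtheorem{cornr}[thmnr]{Corollary}
\theoremstyle{definition}
\newtheorem{dfnnr}[thmnr]{Definition}
\newtheorem{rmknr}[thmnr]{Remark}
\newtheorem{quesnr}[thmnr]{Question}

\begin{document}

\title{Expanding self-covers and exotic infranilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Shub, Franks and Gromov, a closed manifold with an expanding self-cover is homeomorphic to an infranilmanifold. Farrell and Jones found that it need not be diffeomorphic to one. We determine which smooth manifolds occur in every dimension other than four: If an infranilmanifold admits an expanding map, then so does every smooth manifold homeomorphic to it. In particular, every exotic torus of dimension at least five has an expanding map. We also show that a smooth self-cover is homotopic to an expanding map if and only if the manifold is aspherical and the induced endomorphism of the fundamental group expands word length.
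\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
All manifolds in this paper are connected. A \emph{self-cover} of a closed smooth manifold $M$ is a smooth local diffeomorphism $p:M\to M$, and it is \emph{nontrivial} if it has more than one sheet. Van Limbeek \cite{vL} asks for a classification of the manifolds that have nontrivial self-covers. The classical case of this problem, and the model for the others, is that of expanding maps.

\begin{dfnnr}
A self-cover $f$ of $M$ is \emph{expanding} if, for some (equivalently, any) Riemannian metric, there are constants $c>0$ and $\lambda>1$ with $\|Df^m v\|\geq c\lambda^m\|v\|$ for all $v\in TM$ and $m\geq1$.
\end{dfnnr}

\begin{quesnr}\label{q:main}
Which closed smooth manifolds admit an expanding map?
\end{quesnr}

The basic examples are algebraic. An integer matrix whose eigenvalues lie outside the unit circle defines an expanding map of a torus. More generally, let $G$ be a simply connected nilpotent Lie group whose Lie algebra has a \emph{positive grading}, that is, a decomposition $\frg=\bigoplus_{i\geq1}\frg_i$ with $[\frg_i,\frg_k]\subseteq\frg_{i+k}$. Then every infranilmanifold modeled on $G$ has an expanding affine map, and no other infranilmanifold does. This is a theorem of Der\'e \cite{Dere}; see also \cite{ES, DD, Cornulier}.

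Up to homeomorphism there are no further examples. Shub \cite{Shub69, Shub70}, Franks \cite{Franks} and Gromov \cite{Gromov} proved that every expanding map is topologically conjugate to an affine map of an infranilmanifold (see \cite{Dekimpe} for the precise formulation).

This does not answer Question \ref{q:main}, because the conjugacy is not smooth, and an infranilmanifold of dimension at least five typically has many smooth structures. Farrell--Jones \cite{FJ} constructed expanding maps on connected sums of tori with exotic spheres. Farrell--Gogolev \cite{FG} constructed them on certain mapping tori that are homeomorphic, but not PL homeomorphic, to a torus. Both constructions use the special form of the manifold. To our knowledge, it has remained open which exotic tori carry expanding maps, and likewise for flat manifolds and nilmanifolds.

Our first theorem says that the smooth structure is never an obstruction.

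\begin{thmnr}\label{thm:class}
Let $M$ be a closed smooth manifold of dimension $n\neq4$. Then $M$ admits an expanding map if and only if it is homeomorphic to an infranilmanifold whose Lie algebra has a positive grading.
\end{thmnr}

\begin{cornr}\label{cor:flat}
In dimension $n\neq 4$, every smooth manifold homeomorphic to a torus, or to any closed flat manifold, admits an expanding map.
\end{cornr}

We can also say which self-covers can be made expanding. Write $|\cdot|$ for a word length on $\Gamma=\pi_1(M)$. We say that $p$ is \emph{expanding on $\pi_1$} if, for some choice of base path, the induced endomorphism $\varphi$ of $\Gamma$ satisfies
\begin{equation}\label{eq:word}
|\varphi^m(\gamma)|\geq c\lambda^m|\gamma|\qquad(\gamma\in\Gamma,\ m\geq1)
\end{equation}
with constants $c>0$ and $\lambda>1$. Shub and Franks observed that an expanding map has this property and that its underlying manifold is aspherical. We prove the converse.

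\begin{thmnr}\label{thm:htpy}
Let $p$ be a self-cover of a closed smooth manifold $M$ of dimension $n\neq4$. Then $p$ is homotopic to an expanding map if and only if $M$ is aspherical and $p$ is expanding on $\pi_1$.
\end{thmnr}

\subsection{Smoothing an affine map}
Both theorems come from a criterion for realizing a given affine map on a given smooth structure. A \emph{smoothing} $\Sigma$ of an infranilmanifold $N$ is a smooth structure on its underlying topological manifold, and $N_\Sigma$ denotes the resulting smooth manifold. Two smoothings $\Sigma$ and $\Sigma'$ are \emph{isotopic} if some diffeomorphism $N_\Sigma\to N_{\Sigma'}$ is topologically isotopic to the identity. For an affine self-cover $A$, we write $A^*\Sigma$ for the pullback smoothing, and $\lambda_-\leq\lambda_+$ for the smallest and largest moduli of the eigenvalues of the linear part of $A$.

\begin{thmnr}\label{thm:real}
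Let $N$ be an infranilmanifold of dimension $n\geq5$, let $A$ be an expanding affine self-cover of $N$, and let $\Sigma$ be a smoothing of $N$. The following are equivalent:
\begin{enumerate}[(i)]
\item $A^*\Sigma$ is isotopic to $\Sigma$,
\item $A$ is homotopic to a smooth self-cover of $N_\Sigma$,
\item $A$ is homotopic to a smooth expanding map $f$ of $N_\Sigma$.
\end{enumerate}
If these hold and $0<\varepsilon<\lambda_--1$, then $f$ can be chosen so that, for some $c>0$ and all $v\in TN_\Sigma$ and $m\geq1$,
\begin{equation}\label{eq:pinch}
c\,(\lambda_--\varepsilon)^m\|v\|\leq\|Df^mv\|\leq c^{-1}(\lambda_++\varepsilon)^m\|v\|.
\end{equation}
\end{thmnr}

By \cite{Shub69}, the map $f$ is topologically conjugate to $A$. So Theorem \ref{thm:real} and the Shub--Franks--Gromov theorem together list all expanding maps on a given smooth manifold of dimension at least five, up to topological conjugacy. Condition (i) is an equation in the finite group $[N,\Top/\Or]$, and it does not always hold. For the manifolds of Farrell and Jones it reads as follows.

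\begin{cornr}\label{cor:sum}
Let $S$ be a homotopy sphere of dimension $n\geq5$, and let $A$ be an integer $n\times n$ matrix whose eigenvalues lie outside the unit circle. Then $T^n\# S$ has an expanding map inducing $A$ on the fundamental group if and only if $(\det A-1)[S]=0$ in the group $\Theta_n$ of homotopy spheres.
\end{cornr}

\begin{rmknr}
For an exotic torus, the proof of Theorem \ref{thm:class} uses a scalar matrix $A$, so that $\lambda_-=\lambda_+$. By \eqref{eq:pinch}, every exotic torus of dimension at least five therefore has expanding maps for which all Lyapunov exponents, of all invariant measures, lie in an arbitrarily short interval.
\end{rmknr}

\subsection{Other self-covers}
A self-cover is \emph{strongly regular} if all its iterates are regular covers. Van Limbeek \cite{vL} showed that a strongly regular expanding map is topologically conjugate to a linear map of a torus. Every self-cover of a manifold with abelian fundamental group is strongly regular, so Corollary \ref{cor:flat} gives the exact converse.

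\begin{cornr}
A closed smooth manifold of dimension $n\neq4$ admits a strongly regular expanding map if and only if it is homeomorphic to a torus.
\end{cornr}

Without any assumption of expansion, self-covering manifolds with abelian fundamental group have been studied by Qin--Su--Wang \cite{QSW} and Qin--Su \cite{QS}. The easier half of our argument settles the existence of smooth self-covers in the aspherical, virtually nilpotent case. We call a grading $\frg=\bigoplus_{i\geq0}\frg_i$ \emph{nonnegative}, and \emph{nontrivial} if $\frg\neq\frg_0$.

\begin{cornr}\label{cor:cover}
Let $M$ be a closed aspherical smooth manifold of dimension $n\neq4$ with virtually nilpotent fundamental group. Then $M$ admits a nontrivial self-cover if and only if the associated real nilpotent Lie algebra has a nontrivial nonnegative grading.
\end{cornr}

The smoothing theory that we use fails in dimension four, and we prove nothing there.

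\begin{quesnr}
Is every closed smooth $4$-manifold with an expanding map diffeomorphic to an infranilmanifold?
\end{quesnr}

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the results we need on infranilmanifolds and smoothings.

Condition (i) of Theorem \ref{thm:real} provides a smooth self-cover of $N_\Sigma$ homotopic to $A$, but gives no information about its derivative. We lift this self-cover to a very large finite cover of $N_\Sigma$ that is again diffeomorphic to $N_\Sigma$. Lifting does not change bounds on derivatives, a fact that is also central to \cite{FJ, FG}. In Section \ref{sec:periodic} we show that the lifted map can be described by finitely many periodic charts, and that in these charts it is joined to the affine map by finitely many periodic isotopies. That exotic tori and nilmanifolds have standard finite covers is known from \cite[Chapter 15A]{Wall} and from Davis's appendix to \cite{FKS}. We need this fact together with its one-parameter version.

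In Section \ref{sec:sparse} we find a triangulation of $N$ whose codimension-one skeleton is met at most $n$ times by each orbit segment of a prescribed length $T$. This is a smooth form of the general position arguments of Kulesza \cite{Kulesza} and Lindenstrauss \cite{Lind}.

Section \ref{sec:constr} combines these two ingredients and contains the main new idea. We run the isotopies slowly, so as to make the map exactly affine outside a neighborhood of the skeleton and its preimage. Inside that neighborhood the derivative is bounded by a constant that does not depend on the triangulation or on $T$. During $T$ steps an orbit therefore loses a bounded factor and gains an exponential one. Section \ref{sec:proofs} deduces the results stated above.

\section{Preliminaries on infranilmanifolds and smoothings}\label{sec:prelim}

\subsection{Infranilmanifolds}
Let $G$ be a simply connected nilpotent Lie group with Lie algebra $\frg$. The group $\Aff(G)=G\rtimes\Aut(G)$ acts on $G$. An \emph{infranilmanifold} is a quotient $N=\Gamma\backslash G$, where $\Gamma$ is a torsion-free, discrete, cocompact subgroup of $G\rtimes F$ for a finite group $F\subseteq\Aut(G)$. The lattice $\Lambda:=\Gamma\cap G$ has finite index in $\Gamma$. We fix a left-invariant, $F$-invariant Riemannian metric on $G$, which descends to $N$.

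An \emph{affine self-cover} $A$ of $N$ is induced by an element $\tA\in\Aff(G)$ such that $\varphi(\gamma):=\tA\gamma\tA^{-1}$ lies in $\Gamma$ for all $\gamma\in\Gamma$. In the left-invariant trivialization of $TG$, the derivative of $\tA$ is a constant $L\in\Aut(\frg)$, called the \emph{linear part}. The cover $A$ has $|\det L|$ sheets. It is expanding exactly when all eigenvalues of $L$ have modulus greater than $1$.

We use the following two rigidity theorems.

\begin{thmnr}[Lee--Raymond \cite{LR}]\label{thm:LR}
Every finitely generated, torsion-free, virtually nilpotent group is the fundamental group of an infranilmanifold. Every injective endomorphism of this group with image of finite index is induced by an affine self-cover.
\end{thmnr}

\begin{thmnr}[Farrell--Hsiang \cite{FH}]\label{thm:FH}
Let $N$ be an infranilmanifold and let $X$ be $N$ or $N\times[0,1]$, with $\dim X\geq5$. Any homotopy equivalence from a compact manifold to $X$ that restricts to a homeomorphism of the boundaries is homotopic, relative to the boundary, to a homeomorphism.
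\end{thmnr}

In dimension at most three, every closed manifold homotopy equivalent to an infranilmanifold is diffeomorphic to it. In dimension three this uses geometrization. By the affine rigidity in \cite{LR}, the diffeomorphism can be chosen in any given homotopy class of homotopy equivalences.

Let $\frg_{\bb Q}$ be the rational span of $\log\Lambda$, and set $G_{\bb Q}:=\exp\frg_{\bb Q}$.

\begin{thmnr}[Der\'e \cite{Dere}; see also \cite{DD}]\label{thm:Dere}
An infranilmanifold $N=\Gamma\backslash G$ admits an expanding map (respectively, a nontrivial self-cover) if and only if $\frg$ has a positive (respectively, nontrivial nonnegative) grading. In that case, after conjugating $\Gamma$ in $\Aff(G)$, one may assume that $\Gamma\subseteq G_{\bb Q}\rtimes F$, where $F$ is a finite group of automorphisms of $\frg_{\bb Q}$ that preserves a grading of $\frg_{\bb Q}$ of the same kind.
\end{thmnr}

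\subsection{Smoothings}
Two smoothings of a closed manifold $X$ are \emph{concordant} if they are the two ends of a smoothing of $X\times[0,1]$.

\begin{thmnr}[{Kirby--Siebenmann \cite[Essays I, IV, V]{KS}}]\label{thm:KS}
Let $X$ be a closed smooth manifold of dimension at least five. Concordant smoothings of $X$ are isotopic. The isotopy classes of smoothings are in bijection with $[X,\Top/\Or]$. The bijection sends the given smooth structure to the constant class and commutes with pullback by smooth covering maps.
\end{thmnr}

The space $\Top/\Or$ is a $2$-connected infinite loop space with finite homotopy groups, and $\pi_i(\Top/\Or)=\Theta_i$ for $i\geq5$; see \cite{BV, KM, KS}.

We also need the one-parameter version of this theorem. Suppose that $X$ has dimension $n\geq5$ and that its tangent bundle is framed. The space of smoothings of $X$ is then weakly equivalent to the space of maps $X\to\Top(n)/\Or(n)$. The equivalence is defined in terms of the tangent microbundle, so it commutes with pullback to covers. Moreover, the component of the given smooth structure is a component of $\mathrm{Homeo}(X)/\mathrm{Diff}(X)$. A topological isotopy from the identity to a diffeomorphism defines a loop in this component, which gives the following statement.

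\begin{thmnr}[{\cite[Essays II, V]{KS}, \cite{BL}}]\label{thm:param}
Let $X$ be a closed framed smooth manifold of dimension $n\geq5$. Each topological isotopy from the identity to a diffeomorphism of $X$ has an obstruction class in $[X,\Omega(\Top(n)/\Or(n))]$ with these properties:
\begin{enumerate}[(i)]
\item If the class is trivial, the isotopy is homotopic, relative to its endpoints, to a smooth isotopy.
\item The class of the lifted isotopy on a finite cover of $X$, with the lifted framing, is the pullback of the class on $X$.
\end{enumerate}
\end{thmnr}

For $n\geq5$, the space $\Top(n)/\Or(n)$ is $2$-connected and its homotopy groups are finite in degrees at most $n+1$. Indeed, in degrees at most $n$ they agree with those of $\Top/\Or$ \cite[Essay V, \S5]{KS}. In degree $n+1$ the group is $\pi_0\mathrm{Diff}(D^n\text{ rel }\partial)$ by Morlet's theorem \cite{BL}, and this equals $\Theta_{n+1}$ by Cerf's theorem \cite{Cerf}.

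\section{Periodic charts}\label{sec:periodic}

In this section $N=\Gamma\backslash G$ is an infranilmanifold of dimension $n\geq5$. If $\Sigma$ is a smoothing of $N$, we write $G_\Sigma$ for $G$ with the lifted smooth structure. The symbol $G$ alone always refers to the standard one.

\begin{dfnnr}
A homeomorphism of $G$ is \emph{periodic} if it commutes with a finite index subgroup of $\Gamma$. An isotopy is \emph{periodic} if all of its stages commute with one such subgroup.
\end{dfnnr}

By cocompactness, a periodic homeomorphism moves points by a bounded distance. Similarly, a periodic diffeomorphism and its inverse have bounded derivatives with respect to any $\Gamma$-invariant metrics. For a periodic isotopy these bounds are uniform in the time parameter.

\begin{lemnr}\label{lem:die}
Let $Y$ be a simply connected space such that $\pi_i(Y)$ is finite for $i\leq n$. Then every map from an $n$-dimensional infranilmanifold to $Y$ becomes null-homotopic on some finite cover.
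\end{lemnr}

\begin{proof}
Finitely generated virtually nilpotent groups are good in the sense of Serre \cite[I.2.6]{Serre}. So every cohomology class of positive degree with finite coefficients vanishes on a subgroup of finite index. Since infranilmanifolds are aspherical, the same holds for their cohomology and their finite covers.

Suppose that, on some finite cover $N'$, the map lifts to the $(i-1)$-connected cover of $Y$, where $2\leq i\leq n$. The obstruction to lifting it to the $i$-connected cover lies in $H^i(N';\pi_i(Y))$, so it vanishes on a further finite cover. By induction, the map on some finite cover factors through an $n$-connected space. It is then null-homotopic.
\end{proof}

\begin{propnr}\label{prop:periodic}\mbox{}
\begin{enumerate}[(i)]
\item For every smoothing $\Sigma$ of $N$, there is a diffeomorphism $\eta_0:G_\Sigma\to G$ that is joined to the identity by a periodic topological isotopy.
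\item If a diffeomorphism $g:G\to G$ is joined to the identity by a periodic topological isotopy, then it is joined to the identity by a periodic smooth isotopy.
\end{enumerate}
\end{propnr}

\begin{proof}
(i) By Theorem \ref{thm:KS} and Lemma \ref{lem:die} with $Y=\Top/\Or$, the pullback of $\Sigma$ to some finite cover of $N$ is isotopic to the standard structure. Lift the isotopy to $G$, starting from the identity. All of its stages commute with the fundamental group of that cover.

(ii) The isotopy commutes with a finite index subgroup $\Lambda'\subseteq\Lambda$. It therefore descends to $\Lambda'\backslash G$, which is framed by left-invariant vector fields. The space $Y=\Omega(\Top(n)/\Or(n))$ satisfies the hypotheses of Lemma \ref{lem:die}. Hence the obstruction class of Theorem \ref{thm:param} vanishes on some finite cover $\Lambda''\backslash G$. On this cover, the isotopy is homotopic relative to its endpoints to a smooth isotopy. The lift of the smooth isotopy that starts at the identity of $G$ commutes with $\Lambda''$. It ends at $g$, because the two isotopies are homotopic relative to their endpoints.
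\end{proof}

\section{Rarely visited skeleta}\label{sec:sparse}

We now construct the region to which the exotic structure will be confined. For a subset $Z\subseteq N$ and $r>0$, we write $U_r(Z)$ for the open $r$-neighborhood of $Z$.

\begin{lemnr}\label{lem:skel}
Let $A$ be a smooth expanding map of a closed $n$-manifold $N$, and let $T\geq1$. Then $N$ has a smooth triangulation whose $(n-1)$-skeleton $Z$ satisfies
$$\#\{0\leq t\leq T\mid A^tx\in Z\}\leq n\qquad\text{for all }x\in N.$$
\end{lemnr}

\begin{proof}
The fixed points of an iterate of $A$ are isolated, so $A$ has finitely many periodic points of period at most $T$. Choose a smooth triangulation whose $(n-1)$-skeleton $Z_0$ avoids them. By compactness there are an open neighborhood $W$ of $Z_0$ and a number $r>0$ such that
\begin{equation}\label{eq:sep}
d(y,A^ty)\geq r\qquad(y\in W,\ 1\leq t\leq T).
\end{equation}

The $(n+1)$-tuples $(y_0,\dots,y_n)$ of points at mutual distance at least $r$ form a compact set. So there are vector fields $X_1,\dots,X_k$ on $N$ whose values span $\bigoplus_iT_{y_i}N$ at every such tuple. For $v\in\bb R^k$, let $\psi_v$ be the time-one map of $\sum_l v_lX_l$. Choose an open ball $B$ about $0\in\bb R^k$ so small that:
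\begin{itemize}
\item $\psi_v^{-1}(Z_0)\subseteq W$ for all $v\in B$, and
\item for every tuple as above, $v\mapsto(\psi_v(y_0),\dots,\psi_v(y_n))$ is a submersion on $B$.
\end{itemize}

Fix times $0\leq t_0<\dots<t_n\leq T$ and open simplices $\sigma_0,\dots,\sigma_n$ of $Z_0$. Consider the map
$$(x,v)\longmapsto\big(\psi_v(A^{t_0}x),\dots,\psi_v(A^{t_n}x)\big)$$
on the open subset of $N\times B$ where all the points $A^{t_i}x$ lie in $W$. By \eqref{eq:sep} these points are at mutual distance at least $r$, so the map is a submersion. The preimage of $\sigma_0\times\dots\times\sigma_n$ is therefore a submanifold of codimension at least $n+1$ in $N\times B$. Its dimension is less than $k$, so its projection to $B$ has measure zero.

There are finitely many choices of times and simplices. For $v$ outside the corresponding null sets, the skeleton $Z:=\psi_v^{-1}(Z_0)$ has the required property.
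\end{proof}

\begin{cornr}\label{cor:sparse}
Let $Z$ be as in Lemma \ref{lem:skel} and set $Z':=Z\cup A^{-1}(Z)$. There is $\rho>0$ such that
$$\#\{0\leq t<T\mid A^tx\in U_{4\rho}(Z')\}\leq2n\qquad\text{for all }x\in N.$$
\end{cornr}

\begin{proof}
The bound holds with $Z'$ in place of $U_{4\rho}(Z')$. Suppose that it fails for a sequence of radii tending to $0$. After passing to a subsequence, the corresponding points $x$ converge and violate the bound at the same $2n+1$ times. Since $Z'$ is closed, their limit violates the bound for $Z'$, a contradiction.
\end{proof}

\section{Construction of the expanding map}\label{sec:constr}

This section is devoted to the following statement, which is the substantial part of Theorem \ref{thm:real}.

\begin{propnr}\label{prop:main}
Let $N=\Gamma\backslash G$ be an infranilmanifold of dimension $n\geq5$, let $A$ be an expanding affine self-cover, and let $\Sigma$ be a smoothing such that $A^*\Sigma$ is isotopic to $\Sigma$. Let $0<\varepsilon<(\lambda_--1)/2$. Then there are a smooth self-cover $f$ of $N_\Sigma$ homotopic to $A$, a Riemannian metric on $N_\Sigma$, and an integer $T\geq1$ such that
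\begin{equation}\label{eq:goal}
(\lambda_--2\varepsilon)^T\|v\|\leq\|Df^Tv\|\leq(\lambda_++2\varepsilon)^T\|v\|\qquad(v\in TN_\Sigma).
\end{equation}
\end{propnr}

Fix a $\Gamma$-invariant Riemannian metric on $G_\Sigma$. We use it only to measure tangent vectors to $G_\Sigma$. Distances in $G$ and in $N$ always refer to the left-invariant metric.

The order of the choices matters. We first fix finitely many periodic maps and a constant $C$ that bounds them. Then we choose the time $T$, then the triangulation, and last of all the finite cover on which $f$ is defined.

\subsection{The periodic data}
By hypothesis there is a diffeomorphism $\theta:N_\Sigma\to N_{A^*\Sigma}$ that is topologically isotopic to the identity. Lifting the isotopy gives a homeomorphism $\widetilde\theta$ of $G$, joined to the identity through homeomorphisms that commute with $\Gamma$. Since $A\theta$ is a smooth self-cover of $N_\Sigma$, its lift
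$$P:=\tA\,\widetilde\theta$$
is a diffeomorphism of $G_\Sigma$. It satisfies $P\gamma=\varphi(\gamma)P$ for all $\gamma\in\Gamma$.

Let $\eta_0:G_\Sigma\to G$ be given by Proposition \ref{prop:periodic}(i), and set
$$\cE:=\{\gamma\eta_0\gamma^{-1}\mid\gamma\in\Gamma\}.$$
This set is finite because $\eta_0$ is periodic. The group $\Gamma$ acts smoothly on both $G_\Sigma$ and $G$. Hence each element of $\cE$ is a diffeomorphism $G_\Sigma\to G$ that is periodically isotopic to the identity. We regard these maps as charts.

For $\eta,\eta'\in\cE$, the following diffeomorphism of $G$ measures how far $P$ is from being affine in these charts:
\begin{equation}\label{eq:g}
g^{\eta,\eta'}:=\tA^{-1}\eta'P\eta^{-1}=(\tA^{-1}\eta'\tA)\,\widetilde\theta\,\eta^{-1}.
\end{equation}
If an isotopy commutes with a finite index subgroup $\Gamma'$, then its conjugate by $\tA^{-1}$ commutes with $\varphi^{-1}(\Gamma')$, which also has finite index. So all three factors on the right of \eqref{eq:g} are periodically isotopic to the identity. By Proposition \ref{prop:periodic}(ii), we can choose a periodic smooth isotopy $(g_s^{\eta,\eta'})_{0\leq s\leq1}$ from the identity to $g^{\eta,\eta'}$.

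Only finitely many maps and isotopies have been chosen. Hence there is a constant $C\geq1$ with the following properties, for all $\eta,\eta'\in\cE$ and $s\in[0,1]$, where we abbreviate $g_s=g_s^{\eta,\eta'}$:
\begin{enumerate}[(a)]
\item The derivatives of $P$, $\tA$, $\eta$, $g_s$ and of their inverses have norm at most $C$, and $\|\partial_sg_s\|\leq C$.
\item The maps $\widetilde\theta$, $\eta$ and $g_s$ move each point by a distance at most $C$.
\item For all $m\geq0$, we have $\|L^m\|\leq C(\lambda_++\varepsilon)^m$ and $\|L^{-m}\|\leq C(\lambda_--\varepsilon)^{-m}$.
\end{enumerate}

\subsection{The time, the skeleton and the cover}
Set $K:=(2C^4)^{2n}\,C^{3(2n+1)}$. Choose $T>2n$ so large that
\begin{equation}\label{eq:T}
K(\lambda_++\varepsilon)^T\leq(\lambda_++2\varepsilon)^T\quad\text{and}\quad K(\lambda_--\varepsilon)^{2n-T}\leq(\lambda_--2\varepsilon)^{-T}.
\end{equation}
For this $T$, let $Z$, $Z'$ and $\rho$ be given by Lemma \ref{lem:skel} and Corollary \ref{cor:sparse}. Choose a function $\tau:N\to[0,1]$, smooth for the standard structure, with
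$$\tau=1\ \text{ on }U_\rho(Z'),\qquad\tau=0\ \text{ outside }U_{2\rho}(Z').$$

For $j\geq1$, set $\Gamma_j:=\varphi^j(\Gamma)$, and let $\pi_j:G\to N$ be the composition of $\tA^{-j}$ with the projection $G\to N$. Then $\pi_j$ is a universal covering map with deck group $\Gamma_j$, and $\pi_j\tA=A\pi_j$. It is Lipschitz with constant $\kappa_j:=\|L^{-j}\|$, and $\kappa_j\to0$. Fix $j$ so large that:
\begin{enumerate}[(1)]
\item $3C^2\kappa_j<\rho/2$,
\item $C\kappa_j\sup\|d\tau\|\leq1/(2C)$, and
\item every sequence $y_0,\dots,y_{T-1}$ in $N$ with $d(y_{t+1},Ay_t)\leq3C^2\kappa_j$ for all $t$ satisfies $d(y_t,A^ty_0)<\rho$ for all $t$.
\end{enumerate}
Condition (3) holds for large $j$ because $T$ is fixed and $A$ is Lipschitz.

We will construct the expanding map on
$$M_j:=\Gamma_j\backslash G_\Sigma.$$
Since $A^j\pi_j$ is the projection $G\to N$, the map $\pi_j$ induces a diffeomorphism $M_j\to N_{(A^j)^*\Sigma}$. Isotopies lift to covers, so $(A^j)^*\Sigma$ is isotopic to $\Sigma$. Thus $M_j$ is diffeomorphic to $N_\Sigma$, by a diffeomorphism isotopic to the map induced by $\pi_j$.

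\subsection{The map}
We call the components of $\pi_j^{-1}(N\setminus Z)$ \emph{cells}. The components of $N\setminus Z$ are open simplices, so each cell projects homeomorphically to one of them, and $\Gamma_j$ permutes the cells freely. Assign the chart $\eta_0$ to one cell in each orbit. This extends to an assignment $\alpha\mapsto\eta_\alpha\in\cE$ on all cells, with
\begin{equation}\label{eq:equiv}
\eta_{\gamma\alpha}=\gamma\eta_\alpha\gamma^{-1}\qquad(\gamma\in\Gamma_j).
\end{equation}

Let $O$ be a component of $\pi_j^{-1}(N\setminus Z')$. Then $O$ lies in a single cell $\alpha$, and $\tA(O)$ lies in a single cell $\alpha'$. In particular, $\Gamma_j$ also permutes these components freely. For one component $O$ in each orbit, write $g_s=g_s^{\eta_\alpha,\eta_{\alpha'}}$ and define a smooth map $H:G\to G$ by
$$H(y):=g_{\tau(\pi_jy)}(y).$$
Then set
\begin{equation}\label{eq:def}
\tf:=\eta_{\alpha'}^{-1}\,\tA\,H\,\eta_\alpha\qquad\text{on }O.
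\end{equation}
Extend $\tf$ to the other components by the rule
\begin{equation}\label{eq:rule}
\tf\gamma=\varphi(\gamma)\tf\qquad(\gamma\in\Gamma_j),
\end{equation}
and set $\tf:=P$ on $\pi_j^{-1}(Z')$. The rule \eqref{eq:rule} then holds on all of $G$.

\begin{lemnr}\label{lem:bounds}
The map $\tf:G_\Sigma\to G_\Sigma$ is a smooth local diffeomorphism. At every point $x$ we have
$$\|D_x\tf\|\leq2C^4,\qquad\|(D_x\tf)^{-1}\|\leq2C^4,\qquad d(\tf x,\tA x)\leq3C^2.$$
\end{lemnr}

\begin{proof}
Let $O$ be one of the chosen components. Suppose that $x\in O$ and $\pi_jx\in U_{\rho/2}(Z')$. By (b) and (1), the point $\pi_j\eta_\alpha x$ lies in $U_\rho(Z')$, where $\tau=1$. So \eqref{eq:g} and \eqref{eq:def} give $\tf x=Px$. By equivariance, $\tf=P$ on the whole open set $\pi_j^{-1}(U_{\rho/2}(Z'))$. On this set, $\tf$ is smooth and the three bounds follow from (a) and (b).

It remains to consider $\tf$ on a chosen component $O$, since $\Gamma_j$ acts by isometries of both metrics. There \eqref{eq:def} is a composition of smooth maps $G_\Sigma\to G\to G\to G\to G_\Sigma$. With $s=\tau(\pi_jy)$, we have
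$$D_yH=D_yg_s+(\partial_sg_s)(y)\otimes d_y(\tau\circ\pi_j).$$
By (a) and (2), the second term has norm at most $1/(2C)$. The first term and its inverse have norm at most $C$. Hence $D_yH$ is invertible, and it and its inverse have norm at most $2C$. Together with (a), this gives the bounds on the derivative of $\tf$.

Finally, $H\eta_\alpha$ moves points by at most $2C$, the map $\tA$ is $C$-Lipschitz, and $\eta_{\alpha'}^{-1}$ moves points by at most $C$. So $d(\tf x,\tA x)\leq2C^2+C\leq3C^2$.
\end{proof}

By \eqref{eq:rule} and the inclusion $\varphi(\Gamma_j)\subseteq\Gamma_j$, the map $\tf$ descends to a smooth self-cover $f$ of $M_j$. The map $\tA$ satisfies the same rule \eqref{eq:rule}. Since $M_j$ is aspherical, $f$ is homotopic to the map induced by $\tA$. Under the identification of $M_j$ with $N_\Sigma$ made above, $f$ is therefore homotopic to $A$.

\subsection{Expansion}
Call a point $x\in G$ \emph{good} if $d(\pi_jx,Z')>3\rho$, and \emph{bad} otherwise. Along a string of good points, the map $\tf$ is affine up to a change of chart at each end.

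\begin{lemnr}\label{lem:run}
If $x,\tf x,\dots,\tf^{m-1}x$ are all good, then there are $\eta,\eta'\in\cE$ such that $\tf^m=(\eta')^{-1}\tA^m\eta$ near $x$.
\end{lemnr}

\begin{proof}
Let $z$ be a good point, let $\alpha$ be the cell containing $z$, and let $\alpha'$ be the cell containing $\tA z$. We claim that
\begin{equation}\label{eq:affine}
\tf=\eta_{\alpha'}^{-1}\,\tA\,\eta_\alpha\qquad\text{near }z.
\end{equation}
Suppose first that $z$ lies in one of the chosen components. By (b) and (1), the point $\pi_j\eta_\alpha z$ is at distance more than $2\rho$ from $Z'$. So $H$ is the identity near $\eta_\alpha z$, and \eqref{eq:affine} follows from \eqref{eq:def}. The general case follows by applying an element $\gamma\in\Gamma_j$. Indeed, $\varphi(\gamma)\in\Gamma_j$, so \eqref{eq:equiv} gives
$$\varphi(\gamma)\,\big(\eta_{\alpha'}^{-1}\tA\eta_\alpha\big)\,\gamma^{-1}=\eta_{\varphi(\gamma)\alpha'}^{-1}\,\tA\,\eta_{\gamma\alpha}.$$

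Now suppose that $\tf z$ is good as well. By Lemma \ref{lem:bounds}, there is a path from $\tf z$ to $\tA z$ of length at most $3C^2$. By (1), its image under $\pi_j$ has length less than $\rho$, so that image misses $Z$. Hence $\tf z$ lies in the cell $\alpha'$. The chart in which \eqref{eq:affine} ends at $z$ is thus the chart in which it begins at $\tf z$. When we compose the formulas \eqref{eq:affine} along the orbit, all intermediate charts cancel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $x\in G$, and set $x_t:=\tf^tx$ and $y_t:=\pi_jx_t$. By Lemma \ref{lem:bounds}, we have $d(y_{t+1},Ay_t)\leq3C^2\kappa_j$. So by (3), $d(y_t,A^ty_0)<\rho$ for $0\leq t<T$. If $x_t$ is bad, it follows that $A^ty_0\in U_{4\rho}(Z')$. By Corollary \ref{cor:sparse}, at most $2n$ of the points $x_0,\dots,x_{T-1}$ are bad.

The remaining points form at most $2n+1$ strings of consecutive good points, whose total length is between $T-2n$ and $T$. By Lemma \ref{lem:run}, (a) and (c), the derivative of $\tf^m$ along a string of length $m$ has norm at most $C^3(\lambda_++\varepsilon)^m$. Its inverse has norm at most $C^3(\lambda_--\varepsilon)^{-m}$. At each bad point, the derivative of $\tf$ and its inverse have norm at most $2C^4$. Multiplying these estimates, and using $\lambda_--\varepsilon>1$, we obtain
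$$\|D_x\tf^T\|\leq K(\lambda_++\varepsilon)^T,\qquad\|(D_x\tf^T)^{-1}\|\leq K(\lambda_--\varepsilon)^{2n-T}.$$
By \eqref{eq:T}, this gives \eqref{eq:goal} on $M_j$. Transporting $f$ and the metric to $N_\Sigma$ completes the proof.
\end{proof}

\section{The classification}\label{sec:proofs}

We first finish the proof of the realization theorem.

\begin{proof}[Proof of Theorem \ref{thm:real}]
Assume (i), and apply Proposition \ref{prop:main} with $\varepsilon/2$ in place of $\varepsilon$. Iterating \eqref{eq:goal} gives \eqref{eq:pinch}. In particular $f$ is expanding, so (iii) holds. Clearly (iii) implies (ii).

Assume (ii), and let $p$ be a smooth self-cover of $N_\Sigma$ homotopic to $A$. Lift the homotopy through the covering map $A$, starting from the identity. This gives a map $\theta$ homotopic to the identity with $A\theta=p$. The map $\theta:N_\Sigma\to N_{A^*\Sigma}$ is a local diffeomorphism and a homotopy equivalence, so it is a diffeomorphism.

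By Theorem \ref{thm:FH}, there is a homeomorphism of $N\times[0,1]$ that restricts to the identity at one end and to $\theta$ at the other. Pulling back the product smoothing $A^*\Sigma\times[0,1]$ by this homeomorphism gives a concordance between $A^*\Sigma$ and $\Sigma$. Theorem \ref{thm:KS} now gives (i).
\end{proof}

To apply Theorem \ref{thm:real} to an arbitrary smoothing, we need an affine map that preserves it. We use dilations, as in \cite{DD}.

\begin{lemnr}\label{lem:dil}
Let $N$ be an infranilmanifold of dimension $n\geq5$ whose Lie algebra has a positive (respectively, nontrivial nonnegative) grading. For every smoothing $\Sigma$ of $N$, there is an expanding (respectively, nontrivial) affine self-cover $A$ such that $A^*\Sigma$ is isotopic to $\Sigma$.
\end{lemnr}

\begin{proof}
By Theorem \ref{thm:Dere}, we may assume that $\Gamma\subseteq G_{\bb Q}\rtimes F$ and that the grading is rational and $F$-invariant. For an integer $m\geq1$, let $\delta_m$ be the automorphism of $G$ that acts on $\frg_i$ by $m^i$. It commutes with $F$. So for $\gamma=(x,a)\in\Gamma$ we have
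$$\delta_m\gamma\delta_m^{-1}=\big(\delta_m(x)x^{-1}\big)\gamma.$$
By the Baker--Campbell--Hausdorff formula, $\log(\delta_m(x)x^{-1})$ is a polynomial in $m$ with coefficients in $\frg_{\bb Q}$. It vanishes at $m=1$. The set $\log\Lambda$ contains an additive subgroup of full rank in $\frg_{\bb Q}$ \cite[\S5.4]{CG}. Hence $\delta_m(x)x^{-1}\in\Lambda$ whenever $m-1$ is sufficiently divisible.

Applying this to a finite generating set of $\Gamma$, we find $q\geq1$ such that $\delta_m\Gamma\delta_m^{-1}\subseteq\Gamma$ for all $m\equiv1\pmod q$. Fix such an $m>1$ that is also prime to the orders of $\pi_i(\Top/\Or)$ for $i\leq n$. Let $A_0$ be the self-cover induced by $\delta_m$. Its number of sheets is a positive power of $m$, and it is expanding if the grading is positive.

Let $Y$ be the $n$th Postnikov stage of $\Top/\Or$. It is an infinite loop space, and $[N,\Top/\Or]=[N,Y]$. By the transfer, $A_0^*$ is injective on each of the finite groups $H^k(N;\pi_i(Y))$, and hence bijective. The Atiyah--Hirzebruch spectral sequence then shows that $[N,Y]$ is finite and that $A_0^*$ permutes it. So some positive power $A$ of $A_0$ fixes the class of $\Sigma$. By Theorem \ref{thm:KS}, $A^*\Sigma$ is isotopic to $\Sigma$.
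\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class} and Corollary \ref{cor:flat}]
If $M$ has an expanding map, then by the Shub--Franks--Gromov theorem it is homeomorphic to an infranilmanifold with an expanding affine map. The Lie algebra has a positive grading by Theorem \ref{thm:Dere}.

Conversely, suppose that $M$ is homeomorphic to an infranilmanifold $N$ whose Lie algebra has a positive grading. If $n\leq3$, then $M$ is diffeomorphic to $N$, and Theorem \ref{thm:Dere} applies. If $n\geq5$, write $M=N_\Sigma$ and combine Lemma \ref{lem:dil} with Theorem \ref{thm:real}. The corollary follows because an abelian Lie algebra has the positive grading $\frg=\frg_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:htpy}]
Suppose that $p$ is homotopic to an expanding map $f$. Then the universal cover of $M$ is contractible \cite{Shub69}. Any lift $\tf$ has a fixed point $x$, because some power of $\tf^{-1}$ is a contraction. Define $\varphi$ by $\tf\gamma=\varphi(\gamma)\tf$. Then
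$$d(\varphi^m(\gamma)x,x)=d(\tf^m\gamma x,\tf^mx)\geq c\lambda^md(\gamma x,x).$$
Since $d(\gamma x,x)$ is comparable to $|\gamma|$, this gives \eqref{eq:word}.

Conversely, suppose that $M$ is aspherical and that \eqref{eq:word} holds. We begin with the argument of Franks. By \eqref{eq:word}, any ball in $\Gamma$ of radius less than $c\lambda^m/2$ injects into $\Gamma/\varphi^m(\Gamma)$. This set has $[\Gamma:\varphi(\Gamma)]^m$ elements, so $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gromov}, $\Gamma$ is virtually nilpotent. It is torsion-free because $M$ is aspherical. By Theorem \ref{thm:LR}, $\Gamma$ is the fundamental group of an infranilmanifold $N$, and $\varphi$ is induced by an affine self-cover $A$.

We check that $A$ is expanding. The restriction of $\varphi$ to $\Lambda$ extends to an automorphism of $G$. Its derivative $L'$ differs from the linear part $L$ by an inner automorphism, so $L$ and $L'$ agree on $\frg/[\frg,\frg]$. Every eigenvalue of $L$ is a product of eigenvalues on this quotient. It is therefore enough to show that the latter have modulus greater than $1$.

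If not, there is $X\in\frg\setminus[\frg,\frg]$ such that $\|(L')^mX\|$ grows at most polynomially in $m$. For $k\geq1$, choose $\gamma_k\in\Lambda$ within bounded distance of $\exp(kX)$. There are a constant $b>0$, and constants $b_m$ depending only on $m$, such that
$$|\gamma_k|\geq k/b-b\qquad\text{and}\qquad|\varphi^m(\gamma_k)|\leq bk\,\|(L')^mX\|+b_m.$$
Letting $k\to\infty$ in \eqref{eq:word} gives $c\lambda^m\leq b^2\|(L')^mX\|$ for all $m$, a contradiction. So $A$ is expanding.

If $n\leq3$, there is a diffeomorphism $M\to N$ under which $p$ is homotopic to $A$, and we are done. If $n\geq5$, Theorem \ref{thm:FH} lets us write $M=N_\Sigma$ with $p$ homotopic to $A$. Then condition (ii) of Theorem \ref{thm:real} holds, and hence so does condition (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sum}]
Let $q:T^n\to S^n$ be a map of degree one. The smoothing $T^n\# S$ of $T^n$ corresponds to the class $q^*[S]\in[T^n,\Top/\Or]$, where $[S]\in\Theta_n=\pi_n(\Top/\Or)$. The map $qA$ has degree $\det A$, so $A^*q^*[S]=q^*((\det A)[S])$. The top cell of $T^n$ splits off stably and $\Top/\Or$ is an infinite loop space, so $q^*$ is injective. Condition (i) of Theorem \ref{thm:real} is therefore equivalent to $(\det A-1)[S]=0$.
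\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
By Theorems \ref{thm:LR} and \ref{thm:FH}, $M$ is homeomorphic to an infranilmanifold $N$, and diffeomorphic to it if $n\leq3$. A nontrivial self-cover of $M$ gives one of $N$ by Theorem \ref{thm:LR}, and hence a nontrivial nonnegative grading by Theorem \ref{thm:Dere}.

Conversely, suppose that such a grading exists. If $n\leq3$, apply Theorem \ref{thm:Dere}. If $n\geq5$, write $M=N_\Sigma$. Lemma \ref{lem:dil} provides a nontrivial affine self-cover $A$ and a diffeomorphism $\theta:N_\Sigma\to N_{A^*\Sigma}$. Then $A\theta$ is a nontrivial smooth self-cover of $M$.
\end{proof}

\end{document}
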